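\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\St}{{\rm St}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
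\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\subjclass[2020]{14L30 (14D23, 20G10, 20G15)}
\keywords{Reductive stabilisers; \'etale neighbourhoods; algebraic stacks; Steinberg modules}

\title[Points with reductive stabiliser]{Affine \'etale neighbourhoods of points with reductive stabiliser}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a linear algebraic group over an algebraically closed field of any characteristic and let $V$ be a $G$-variety. We prove that every orbit with reductive stabiliser lifts to a closed orbit in an affine $G$-variety \'etale over $V$. This contains Martin's theorem that the points with reductive stabiliser of minimal dimension form an open set. We prove the corresponding theorem for algebraic stacks over an arbitrary base scheme, settling a conjecture stated by Alper and Halpern-Leistner.
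\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a linear algebraic group over an algebraically closed field $k$ and let $V$ be a $G$-variety. Suppose the stabiliser $G_v$ of a point $v\in V$ is reductive. What does the action look like near $v$? Let $V_0$ be the open set on which the dimension of the stabiliser takes its least value, and let $V_{\rm red}$ be the set of points of $V_0$ with reductive stabiliser. Martin proved that $V_{\rm red}$ is open when $G$ is reductive and $V$ is quasi-projective \cite[Thm.~1.1]{Mar}. If $V$ is affine and $G\cdot v$ is a closed orbit in $V_0$, then classical invariant theory already shows that stabilisers near $v$ are reductive. The point of Martin's theorem is that it needs neither affineness nor closed orbits.

Our first main result says that \'etale locally one is always in the classical situation. It makes no assumption on the dimension of $G_v$, the separability of the orbit, the singularities of $V$ or the characteristic of $k$.

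\begin{thm}
\label{thm:main}
 Let $v\in V$ and suppose $G_v$ is reductive. There exist an affine $G$-variety $W$ and an \'etale $G$-equivariant morphism $\psi\colon W\ra V$ such that $\psi^{-1}(G\cdot v)$ is a closed orbit and is mapped isomorphically onto $G\cdot v$. Moreover, every closed orbit in $W$ has reductive stabiliser.
\end{thm}

\noindent For reductive $G$ the converse holds by Richardson's theorem \cite{Rich77}, so the existence of $W$ characterises the points with reductive stabiliser. Applying Theorem~\ref{thm:main} to $V_0$, we recover Martin's theorem, now for any $G$.

\begin{cor}
\label{cor:open}
 $V_{\rm red}$ is open in $V$.
\end{cor}

We mention some earlier results. Corollary~\ref{cor:open} for smooth complex varieties follows from work of Richardson \cite{Rich72}. For a closed orbit of a reductive group in an affine variety, the local structure is given by Luna's slice theorem \cite{Luna} in characteristic 0, and by the work of Bardsley and Richardson \cite{BR} under extra hypotheses in characteristic $p$. Alper, Hall and Rydh proved Theorem~\ref{thm:main}, and its analogue for stacks, when the scheme-theoretic stabiliser is \emph{linearly} reductive \cite{AHR1}, \cite{AHR2}; see also \cite{AHHR}. This covers characteristic 0, but in characteristic $p$ it forces $G_v^0$ to be a torus.

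The extension to all reductive stabilisers is the goal of a programme begun by Alper, Hall and Lim \cite{AHL}. It is stated as a conjecture by Alper and Halpern-Leistner \cite[Conj.~6.15]{AH}, for closed points of stacks over a noetherian base; they record that it is open even for the quotient of a quasi-projective variety by $\GL_n$. Our second main result proves the conjecture, for all points and over any base scheme.

\begin{thm}
\label{thm:stack}
 Let $\cX$ be an algebraic stack with affine stabilisers, quasi-separated and locally of finite presentation over a scheme $S$. Let $x$ be a point of $\cX$ with reductive stabiliser. There is an \'etale morphism
 $$ \xi\colon [\Spec A/\GL_d]\ra \cX $$
 such that $x$ has a unique preimage $w$ and $\xi$ induces an isomorphism between the residual gerbes at $w$ and $x$. In particular, $\xi$ induces an isomorphism of stabiliser group schemes at $w$.
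\end{thm}

\noindent As observed in \cite{AHL} and \cite{AH}, this allows one to drop the characteristic 0 hypothesis from the existence theorem for moduli spaces of Alper, Halpern-Leistner and Heinloth \cite{AHH}, with adequate moduli spaces in place of good ones.

We give two applications to stabilisers that need not have minimal dimension. The first is a Hilbert--Mumford--Kempf theorem for non-affine varieties (see Section~\ref{sec:prelims} for the notation).

\begin{cor}
\label{cor:HM}
 Suppose $G$ and $G_v$ are reductive and $v\in \overline{G\cdot u}$. There is a cocharacter $\lambda$ of $G$ such that $v'= \lim_{a\ra 0}\lambda(a)\cdot u$ exists and lies in $G\cdot v$, $G_u^0\leq P_\lambda$ and $c_\lambda(G_u^0)\leq G_{v'}$.
\end{cor}

If there is an \'etale slice through $v$ then nearby stabilisers are conjugate to subgroups of $G_v$ \cite[Prop.~8.6]{BR}. Without a slice this fails (Example~\ref{exmp:noslice}), but we have the following substitute. Let $G$ act on $G^N$ by simultaneous conjugation and let $\pi_G\colon G^N\ra G^N/G$ be the quotient map.

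\begin{thm}
\label{thm:semicty}
 Suppose $G$ and $G_v$ are reductive. There is a $G$-stable open neighbourhood $O$ of $v$ such that $\pi_G((G_u^0)^N)\subseteq \pi_G((G_v^0)^N)$ for all $u\in O$ and all $N\geq 1$.
\end{thm}

\noindent If $k$ is not algebraic over a finite field, this says that $G_u^0$ has the same $G$-completely reducible degeneration as some subgroup of $G_v^0$ \cite[Lems.~5.2 and 5.3]{Mar}.

Here is an outline of the proof of Theorem~\ref{thm:stack}. The framework is that of \cite{AHR1}, \cite{AHR2} and \cite{AHHR}: one builds a formal neighbourhood, shows that it is effective, and approximates it. In those papers linear reductivity kills the obstructions at each infinitesimal step. In characteristic $p$ any one obstruction can be killed by tensoring with a large Steinberg module, in the spirit of Haboush \cite{Hab}, but there are infinitely many steps. The key observation is that a single Steinberg module deals with all of them (Theorem~\ref{thm:vanishing}). We derive this from a theorem of van der Kallen on algebras with a good filtration. It lets us lift both a faithful vector bundle and enough functions to every order.

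Section~\ref{sec:prelims} collects the results we quote. Section~\ref{sec:vanishing} contains the vanishing theorem, and Section~\ref{sec:complete} applies it to formal neighbourhoods. We prove Theorem~\ref{thm:stack} in Section~\ref{sec:stack}, Theorem~\ref{thm:main} and its corollaries in Section~\ref{sec:main}, and Theorem~\ref{thm:semicty} in Section~\ref{sec:semicty}. The examples in Section~\ref{sec:ex} show that some natural strengthenings are false.

\section{Preliminaries}
\label{sec:prelims}

Varieties are reduced and separated, but need not be irreducible or quasi-projective. Reductive groups need not be connected. A point of a stack has \emph{reductive stabiliser} if the reduced subgroup of its geometric stabiliser is reductive. If $K$ is a closed subgroup scheme of $\GL_n$ over an algebraically closed field, then $\GL_n/K$ is affine if and only if $K_{\rm red}$ is reductive. This follows from \cite[Thm.~A]{Rich77}, since $\GL_n/K_{\rm red}\ra \GL_n/K$ is finite and surjective. As in \cite{AHR2}, a stack is \emph{fundamental} if it has the form $[\Spec A/\GL_n]$; equivalently, it admits an affine morphism to some $B\GL_n$.

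For a cocharacter $\lambda$ of a reductive group $G$, let $P_\lambda$ be the group of those $g\in G$ for which $c_\lambda(g):= \lim_{a\ra 0}\lambda(a)g\lambda(a)^{-1}$ exists. We use Kempf's theorem in the following form \cite{Kempf}, \cite[Sec.~4]{BMRT}. If $V$ is affine, $u\in V$ and $Z$ is a closed $G$-stable subset meeting $\overline{G\cdot u}$, then there exists $\lambda$ such that $\lim_{a\ra 0}\lambda(a)\cdot u$ exists and lies in $Z$, and $G_u\leq P_\lambda$. The group $c_\lambda(G_u)$ then fixes the limit.

We write $\Gamma$ for a general linear group scheme over $\ZZ$. All $\Gamma$-modules are rational. A \emph{lattice} is a $\Gamma$-module that is free of finite rank over $\ZZ$. Any finite subset of a $\Gamma$-module lies in the image of a $\Gamma$-map from a lattice \cite{Serre}. A \emph{$\Gamma$-algebra over $\Lambda$} is a commutative $\Lambda$-algebra $A$ on which $\Gamma$ acts by $\Lambda$-algebra automorphisms, and an \emph{$(A,\Gamma)$-module} is an $A$-module $M$ with a compatible $\Gamma$-action. The groups $H^i(\Gamma,M)$ are the same whether computed over $\ZZ$ or over $\Lambda$. They commute with flat base change and direct limits, and they agree with the cohomology of the associated sheaf on $[\Spec A/\Gamma]$.

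\begin{thm}[{\cite{Ses}, \cite{FvdK}, \cite[Thm.~10.5]{vdK2}}]
\label{thm:fg}
 Let $A$ be a finitely generated $\Gamma$-algebra over a noetherian ring $\Lambda$ and let $M$ be a finitely generated $(A,\Gamma)$-module. Then $A^\Gamma$ is a finitely generated $\Lambda$-algebra and each $H^i(\Gamma,M)$ is a finitely generated $A^\Gamma$-module. If $J$ is a $\Gamma$-stable ideal, then every element of $(A/J)^\Gamma$ has a positive power that lifts to $A^\Gamma$.
\end{thm}

\begin{lem}
\label{lem:shrink}
 With $A$ as above, any open neighbourhood of a closed substack $\cW_0$ of $[\Spec A/\Gamma]$ contains a fundamental open neighbourhood of $\cW_0$.
\end{lem}

\begin{proof}
 Let $J$ and $J'$ be the stable ideals of $\cW_0$ and of the complement of the neighbourhood. Then $A/(J\cap J')= A/J\times A/J'$, so the idempotent $(1,0)$ lifts to some $f\in A^\Gamma$. Take $[\Spec A_f/\Gamma]$.
\end{proof}

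The next two results concern $\SL_n$ over an algebraically closed field of characteristic $p>0$. We write $\nabla(\mu)$ for the induced module of highest weight $\mu$ and $\rho$ for the sum of the fundamental weights. Recall that a module with a good filtration has no higher cohomology \cite[II.4]{Jan}.

\begin{thm}[{Grosshans \cite{Gr}, Mathieu \cite{Mat}; see \cite[Sec.~2]{vdK1}, \cite{FvdK}}]
\label{thm:grosshans}
 A finitely generated $\SL_n$-algebra $A$ has an exhaustive multiplicative filtration $0= A_{\leq -1}\subseteq A_{\leq 0}\subseteq \cdots$ by $\SL_n$-submodules with the following properties. The algebra $\gr A$ embeds equivariantly in a finitely generated $\SL_n$-algebra $A^\sharp$ with a good filtration, and for some $s\geq 1$ the $p^s$-th power of every element of $A^\sharp$ lies in $\gr A$.
\end{thm}

\begin{thm}[{van der Kallen \cite[Prop.~1.4]{vdK2}}]
\label{thm:vdK}
 Let $A$ be a finitely generated $\SL_n$-algebra with a good filtration and let $M$ be a finitely generated $(A,\SL_n)$-module. Then $\nabla(t\rho)\otimes \nabla(t\rho)\otimes M$ has a good filtration for all sufficiently large $t$.
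\end{thm}

Let $\cZ$ be a closed substack of a noetherian stack $\cX$, with ideal $\cI$. We write $\cX_m$ for the closed substack defined by $\cI^{m+1}$, and $\gr_\cZ\cO_\cX$ for $\bigoplus_m \cI^m/\cI^{m+1}$. One calls $\cX$ \emph{coherently complete along $\cZ$} if ${\rm Coh}(\cX)\ra \varprojlim {\rm Coh}(\cX_m)$ is an equivalence. We need Tannaka duality and a form of Artin algebraisation. Neither involves a reductivity hypothesis.

\begin{thm}[{Hall--Rydh \cite{HR2}; see \cite[Sec.~1]{AHR2}}]
\label{thm:tannaka}
 Let $\cX$ be quasi-excellent and coherently complete along $\cZ$, and let $\cY$ be a noetherian algebraic stack with affine stabilisers. Then $\Hom(\cX,\cY)\ra \varprojlim \Hom(\cX_m,\cY)$ is an equivalence.
\end{thm}

\begin{thm}[{\cite[Lem.~2.11]{AHHR}}]
\label{thm:artin}
 Let $R'$ be an excellent ring and let $R$ be a noetherian $R'$-algebra, complete with respect to an ideal $\fa$, such that $R'\ra R/\fa^2$ is surjective. Let $\cY$ be an algebraic stack of finite type over $R'$ and let $\cZ$ be a closed substack of $\widehat{\cY}:= \cY\otimes_{R'} R$ lying over $\Spec R/\fa$. There exist an \'etale $R'$-algebra $R''$ and closed substacks $\cW_0\subseteq \cW\subseteq \cY\otimes_{R'} R''$ such that:
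 \begin{itemize}
  \item[(a)] there is an isomorphism $\cW_1\cong \widehat{\cY}_1$ over $\cY$ that identifies $\cW_0$ with $\cZ$;
  \item[(b)] $\gr_{\cW_0}\cO_\cW$ and $\gr_\cZ\cO_{\widehat{\cY}}$ are isomorphic as graded $\cO_\cZ$-modules.
 \end{itemize}
\end{thm}

\section{A vanishing theorem}
\label{sec:vanishing}

In this section we remove the good filtration hypothesis from Theorem~\ref{thm:vdK}, at the cost of taking $t= p^r-1$ and asking only for acyclicity. For such $t$ the module $\nabla(t\rho)$ is self-dual, so its tensor square is an endomorphism algebra; this is what deformation theory requires. The idea of treating $\gr A$ as a module over a Frobenius twist of $A^\sharp$ comes from \cite{vdK1}.

\begin{thm}
\label{thm:vanishing}
 Let $A$ be a finitely generated $\Gamma$-algebra over a field $\kappa$ and let $M$ be a finitely generated $(A,\Gamma)$-module. There is a nonzero lattice $E$ such that
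 $$ H^i(\Gamma,\End(E)\otimes M)= 0 \quad\mbox{for all $i>0$}. $$
\end{thm}

\begin{proof}
 In characteristic 0 take $E= \ZZ$. Suppose ${\rm char}(\kappa)= p>0$ and $\Gamma= \GL_n$. Let $E_r$ be the induced lattice of highest weight $(p^r-1)(n-1,\ldots,1,0)$. We show that $E= E_r$ works for all large $r$.

 By flat base change we may assume $\kappa$ is algebraically closed. Since $M$ is a direct summand of the finitely generated $\Gamma$-algebra $A\oplus M$, in which $M^2= 0$, we may assume $M= A$. Set $\mathsf{G}= \SL_n$ over $\kappa$. The quotient $\Gamma_\kappa/\mathsf{G}$ is a torus, so $H^i(\Gamma,-)$ is a subspace of $H^i(\mathsf{G},-)$. As a $\mathsf{G}$-module, $E_r\otimes\kappa$ is the Steinberg module $\St_r= \nabla((p^r-1)\rho)$, which is self-dual. Now filter $A$ as in Theorem~\ref{thm:grosshans}. Since cohomology commutes with direct limits, it is enough to prove that for large $r$,
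 \begin{equation}
 \label{eqn:goal}
  H^i(\mathsf{G},\St_r\otimes \St_r\otimes \gr A)= 0 \quad\mbox{for all $i>0$}.
 \end{equation}

 Let $A^\sharp$ and $s$ be as in Theorem~\ref{thm:grosshans}, and let $\mathsf{G}_s$ be the $s$-th Frobenius kernel of $\mathsf{G}$. The Frobenius twist $A':= (A^\sharp)^{(s)}$ is a finitely generated algebra with a good filtration for the group $\mathsf{G}/\mathsf{G}_s\cong \SL_n$. The relative Frobenius $A'\ra A^\sharp$ is a finite $\mathsf{G}$-equivariant homomorphism with image in $\gr A$. Hence $\gr A$ is a finitely generated $A'$-module. As $\mathsf{G}_s$ acts trivially on the noetherian ring $A'$, it follows that
 $$ M':= (\St_s\otimes \St_s\otimes \gr A)^{\mathsf{G}_s} $$
 is a finitely generated $(A',\mathsf{G}/\mathsf{G}_s)$-module.

 For $r>s$ we have $\St_r\cong \St_s\otimes \St_{r-s}^{(s)}$, and $\St_s$ is injective as a $\mathsf{G}_s$-module \cite[II.3.17--18, II.10.2]{Jan}. So the Lyndon--Hochschild--Serre spectral sequence for $\mathsf{G}_s\unlhd \mathsf{G}$ collapses and gives
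 $$ H^i(\mathsf{G},\St_r\otimes \St_r\otimes \gr A)\cong H^i\bigl(\mathsf{G}/\mathsf{G}_s,\ \St_{r-s}^{(s)}\otimes \St_{r-s}^{(s)}\otimes M'\bigr). $$
 Regarded as a module for $\mathsf{G}/\mathsf{G}_s\cong \SL_n$, $\St_{r-s}^{(s)}$ is $\nabla((p^{r-s}-1)\rho)$. Neither $A'$ nor $M'$ depends on $r$, so Theorem~\ref{thm:vdK} shows that for large $r$ the right-hand side vanishes for all $i>0$. This proves (\ref{eqn:goal}).
\end{proof}

\section{Formal neighbourhoods}
\label{sec:complete}

By a \emph{tower} $M_\bullet$ we mean a sequence of surjections of $\Gamma$-modules $\cdots\ra M_1\ra M_0\ra M_{-1}= 0$. We set $\gr^m M_\bullet= \ker(M_m\ra M_{m-1})$ and $\gr M_\bullet= \bigoplus_m \gr^m M_\bullet$. A map from a lattice $L$ to $M_\bullet$ is a compatible family of $\Gamma$-maps $L\ra M_m$. The next lemma takes over the role played by the exactness of invariants in characteristic 0.

\begin{lem}
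\label{lem:lifting}
 Let $M_\bullet$ be a tower. Suppose $\gr M_\bullet$ is a finitely generated $(D,\Gamma)$-module for some finitely generated $\Gamma$-algebra $D$ over a field. Then for any $c\geq 0$ and any finite subset $\Sigma$ of $M_c$, there is a map from a lattice to $M_\bullet$ whose image in $M_c$ contains $\Sigma$.
\end{lem}

\begin{proof}
 Choose a lattice $L_0$ and a $\Gamma$-map $L_0\ra M_c$ whose image contains $\Sigma$. Let $E$ be the lattice given by Theorem~\ref{thm:vanishing} for $L_0^*\otimes \gr M_\bullet$, and set $L= \End(E)\otimes L_0$. The trace $\End(E)\ra \ZZ$ is surjective, so the composite $L\ra L_0\ra M_c$ has the same image. Since $\End(E)$ is self-dual, $H^1(\Gamma,L^*\otimes \gr^m M_\bullet)= 0$ for every $m$. Thus $\Hom_\Gamma(L,M_m)\ra \Hom_\Gamma(L,M_{m-1})$ is surjective for every $m$, and $L\ra M_c$ extends to a compatible family.
\end{proof}

Completeness statements like the following were conjectured in \cite[Conj.~1.1]{AHL}, and results of this type appear in \cite{AHL}, \cite{AHTW} and \cite{BMK}. We prove the form that we need. The first half of the proof is the usual argument for the theorem on formal functions.

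\begin{prop}
\label{prop:complete}
 Let $B$ be a $\Gamma$-algebra such that $R:= B^\Gamma$ is noetherian and $B$ is finitely generated over $R$. Let $J$ be a $\Gamma$-stable ideal such that $B/J$ is a finitely generated $\Gamma$-algebra over a field, and suppose $R$ is complete with respect to $\fa:= J\cap R$. Then $[\Spec B/\Gamma]$ is coherently complete along the closed substack defined by $J$.
\end{prop}

\begin{proof}
 We first show that for any finitely generated $(B,\Gamma)$-module $P$,
 \begin{equation}
 \label{eqn:ff}
  P^\Gamma= \varprojlim\, (P/J^mP)^\Gamma.
 \end{equation}
 Apply Theorem~\ref{thm:fg} to the Rees algebra $\bigoplus_m J^m$. We find that $\bigoplus_m (J^m)^\Gamma$ is a finitely generated $R$-algebra, and that $\bigoplus_m H^i(\Gamma,J^mP)$ is a finitely generated module over it for $i= 0,1$. Choose homogeneous generators for the algebra and the two modules, all of degree at most $c$, where $c\geq 1$. If $m'\geq m+ (l+1)c$, then a class of degree $m'$ is a sum of terms $b_1\cdots b_ly$, where each $b_j$ is an invariant of positive degree and $y$ has degree at least $m$. Each $b_j$ lies in $\fa$. Hence
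 $$ {\rm im}\bigl(H^i(\Gamma,J^{m'}P)\ra H^i(\Gamma,J^mP)\bigr)\subseteq \fa^lH^i(\Gamma,J^mP). $$
 Taking $i= m= 0$, and noting that $\fa^lP^\Gamma\subseteq (J^lP)^\Gamma$, we see that the submodules $(J^{m}P)^\Gamma$ define the $\fa$-adic topology on the finitely generated $R$-module $P^\Gamma$. So $P^\Gamma= \varprojlim P^\Gamma/(J^mP)^\Gamma$. Taking $i= 1$, we get $\varprojlim H^1(\Gamma,J^mP)= 0$ by Krull's intersection theorem. Now (\ref{eqn:ff}) follows on applying the left exact functor $\varprojlim$ to
 $$ 0\ra P^\Gamma/(J^mP)^\Gamma\ra (P/J^mP)^\Gamma\ra H^1(\Gamma,J^mP). $$

 If $L$ is a lattice, then the $(B,\Gamma)$-maps $L\otimes B\ra P$ form the group $(L^*\otimes P)^\Gamma$. Every finitely generated $(B,\Gamma)$-module has a presentation by modules of the form $L\otimes B$. So (\ref{eqn:ff}) implies that the completion functor is fully faithful.

 Now let $M_\bullet$ be a tower of finitely generated $(B,\Gamma)$-modules with $M_m= M_{m+1}/J^{m+1}M_{m+1}$ for all $m$. Set $D= \bigoplus_m J^m/J^{m+1}$. This is a finitely generated $\Gamma$-algebra over a field, and $\gr M_\bullet$ is generated over $D$ by $M_0$. Lemma~\ref{lem:lifting} gives a map from a lattice $L$ to $M_\bullet$ whose image generates $M_0$. Set $F= L\otimes B$ and $F_m= F/J^{m+1}F$. The maps $F_m\ra M_m$ and $\gr F_\bullet\ra \gr M_\bullet$ are surjective. By the snake lemma, the kernels $K_m= \ker(F_m\ra M_m)$ form a tower, and $\gr K_\bullet$ is a graded $D$-submodule of $\gr F_\bullet$. Hence $\gr K_\bullet$ is finitely generated over $D$, say in degrees at most $c'$.

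 Apply Lemma~\ref{lem:lifting} again to get a map from a lattice $L'$ to $K_\bullet$ whose image generates $K_{c'}$ over $B$. For $m>c'$ we have $\gr^mK_\bullet= (J/J^2)\gr^{m-1}K_\bullet$, so by induction the image of $L'$ generates every $K_m$. We obtain compatible exact sequences
 $$ L'\otimes B/J^{m+1}\ra F_m\ra M_m\ra 0. $$
 By full faithfulness the left-hand maps come from a map $L'\otimes B\ra F$. Its cokernel has completion $M_\bullet$, so the completion functor is essentially surjective.
\end{proof}

\begin{prop}
\label{prop:effective}
 Let $\cdots\ra A_1\ra A_0$ be surjections of finitely generated $\Gamma$-algebras over a noetherian ring $\Lambda$. Set $I_m= \ker(A_m\ra A_0)$ and suppose $A_m= A_{m+1}/I_{m+1}^{m+1}$ for all $m$. Suppose also that $A_0$ is a finitely generated $\Gamma$-algebra over a field. Then there exist
 \begin{itemize}
  \item[(a)] a finitely generated $\Lambda$-algebra $R_0$ with an ideal $\fa_0$, and
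  \item[(b)] a finitely generated $\Gamma$-algebra $A$ over the $\fa_0$-adic completion $R$ of $R_0$, with a $\Gamma$-stable ideal $I\supseteq \fa_0A$,
 \end{itemize}
 such that $A/I^{m+1}\cong A_m$, compatibly in $m$, and $[\Spec A/\Gamma]$ is coherently complete along $[\Spec A_0/\Gamma]$.
\end{prop}

\begin{proof}
 The algebra $\gr A_\bullet$ is generated over $A_0$ by $I_1$, so it is finitely generated over a field. By Lemma~\ref{lem:lifting}, there is a map from a lattice $L$ to $A_\bullet$ whose image generates $A_1$ as a $\Lambda$-algebra. Set $B_0= \Lambda\otimes \Sym(L)$ and $J_0= \ker(B_0\ra A_0)$. The map $B_0\ra A_m$ is surjective modulo $I_m^2$ and $I_m$ is nilpotent, so this map is surjective and carries $J_0$ onto $I_m$.

 Let $R_0= B_0^\Gamma$, which is finitely generated by Theorem~\ref{thm:fg}. Let $\fa_0= J_0\cap R_0$, let $R$ be the $\fa_0$-adic completion of $R_0$, and set $B= B_0\otimes_{R_0} R$ and $J= J_0B$. Then $B^\Gamma= R$ by flatness, $B/J^{m+1}= B_0/J_0^{m+1}$ and $J\cap R= \fa_0R$. So Proposition~\ref{prop:complete} applies to $B$ and $J$. It shows that the surjections $B/J^{m+1}\ra A_m$ come from a map of finitely generated $(B,\Gamma)$-modules $B\ra A$. The cokernel has zero completion, so $A= B/K$ for a $\Gamma$-stable ideal $K$. Set $I= JA$.

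 If the completion of a finitely generated $(B,\Gamma)$-module $M$ is killed by $K$, then the map $K\otimes_B M\ra M$ has zero completion and is therefore zero. Hence $A$ inherits coherent completeness from $B$.
\end{proof}

\section{Proof of Theorem~\ref{thm:stack}}
\label{sec:stack}

We prove a stronger statement, in which the point is replaced by a substack.

\begin{thm}
\label{thm:tube}
 Let $\cX$ and $S$ be as in Theorem~\ref{thm:stack}, let $s\in S$ and let $\cZ$ be a fundamental locally closed substack of the fibre $\cX_s$. There exist a fundamental stack $\cW$ and an \'etale morphism $\xi\colon \cW\ra \cX$ such that $\cW\times_\cX \cZ$ is closed in $\cW_s$ and maps isomorphically onto $\cZ$.
\end{thm}

\begin{proof}
 \emph{Step 1: reductions.} Passing to open substacks, we may assume that $S$ is affine, $\cX$ is quasi-compact and $\cZ$ is closed in $\cX_s$. Write $S= \varprojlim S_\alpha$ with each $S_\alpha$ affine and of finite type over $\ZZ$, and let $s_\alpha$ be the image of $s$. For large $\alpha$, the stack $\cX$ is the pullback of a stack $\cX_\alpha$ of finite presentation over $S_\alpha$ with affine stabilisers \cite[Thm.~2.8]{HR1}. The residue field of $s$ is the direct limit of those of the $s_\alpha$. So for large $\alpha$, both $\cZ$ and its affine morphism to some $B\GL_n$ descend to the fibre of $\cX_\alpha$ over $s_\alpha$. A solution over the local ring of $S_\alpha$ at $s_\alpha$ spreads out to an affine neighbourhood of $s_\alpha$, and then pulls back to a solution over $S$.

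 We may therefore assume that $S= \Spec\Lambda$, where $\Lambda$ is an excellent local ring with residue field $\kappa$, and that $\cZ$ is a closed substack of $\cX$ lying over $\kappa$. Let $\cI$ be its ideal. Write $\cZ= [\Spec D_0/\GL_n]$. Then $\gr_\cZ\cO_\cX$ corresponds to a finitely generated $\GL_n$-algebra $D= \bigoplus_m D_m$ over $\kappa$.
 \smallskip

 \emph{Step 2: a vector bundle on the formal neighbourhood.} Let $L$ be the direct sum of the natural $\GL_n$-lattice and the trivial lattice $\ZZ$. Let $E'$ be the lattice given by Theorem~\ref{thm:vanishing} for $\End(L)\otimes D$, and set $E= E'\otimes L$. Then
 \begin{equation}
 \label{eqn:H2}
  H^2(\GL_n,\End(E)\otimes D_m)= 0 \quad\mbox{for all $m$}.
 \end{equation}
 An element of $\GL_n$, over any ring, that acts trivially on $E$ acts trivially on the summand $E'$ and hence on $L$. So $E$ embeds $\GL_n$ as a closed subgroup of $\Gamma:= \GL_d$ over $\kappa$, where $d$ is the rank of $E$. The quotient $\Gamma/\GL_n$ is affine, so $\cZ\ra B\GL_n\ra B\Gamma$ is an affine morphism. In other words, the vector bundle $\cE_0$ on $\cZ$ defined by $E$ has affine frame bundle.

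 Suppose $\cE_0$ has been lifted to a vector bundle $\cE_{m-1}$ on $\cX_{m-1}$. The obstruction to lifting $\cE_{m-1}$ to $\cX_m$ lies in $H^2(\cZ,{\mathcal E}nd(\cE_0)\otimes \cI^m/\cI^{m+1})$, which is zero by (\ref{eqn:H2}). We thus get compatible vector bundles $\cE_m$ on all the $\cX_m$. The frame bundle of $\cE_m$ is a nilpotent thickening of that of $\cE_0$, so it is an affine scheme $\Spec A_m$. We have $\cX_m= [\Spec A_m/\Gamma]$, and the $A_m$ satisfy the hypotheses of Proposition~\ref{prop:effective}.
 \smallskip

 \emph{Step 3: algebraisation.} Let $R_0$, $\fa_0$, $R$ and $A$ be as in Proposition~\ref{prop:effective}, and set $\widehat{\cX}= [\Spec A/\Gamma]$. This stack is coherently complete along $\cZ$, and its infinitesimal neighbourhoods of $\cZ$ are the $\cX_m$. The ring $R$ is an adic completion of an excellent ring, so it is quasi-excellent by a theorem of Gabber \cite{KS}. By Theorem~\ref{thm:tannaka}, the inclusions $\cX_m\ra \cX$ extend to a morphism $\widehat{\cX}\ra \cX$. This is a morphism over $S$, by the same theorem applied with target $S$.

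 Write $R$ as the union of its finitely generated $R_0$-subalgebras. For a sufficiently large such subalgebra $R'$, there is a fundamental stack $\cY$ of finite type over $R'$ such that $\widehat{\cX}= \cY\otimes_{R'} R$ and $\widehat{\cX}\ra \cX$ factors through an $S$-morphism $\cY\ra \cX$. The ring $R'$ is excellent and surjects onto $R/\fa_0^2R$. Let $\cW_0\subseteq \cW$ be given by Theorem~\ref{thm:artin}, and let $\xi$ be the composite $\cW\ra \cY\ra \cX$. Then $\cW$ is affine over $\cY$, so it is fundamental, and it is of finite type over $S$. The morphism $\xi$ induces isomorphisms $\cW_0\cong \cZ$ and $\cW_1\cong \cX_1$. Moreover, $\gr_{\cW_0}\cO_\cW$ and $\gr_\cZ\cO_\cX$ are abstractly isomorphic as graded $\cO_\cZ$-modules.
 \smallskip

 \emph{Step 4: \'etaleness.} Let $\cJ$ be the ideal of $\cW_0$. As $\cW_1\cong \cX_1$, we have $\cJ= \cI\cO_\cW+ \cJ^2$. By Nakayama's lemma, $\cJ= \cI\cO_\cW$ near $\cW_0$, and by Lemma~\ref{lem:shrink} we may assume this holds everywhere. Thus $\cW\times_\cX\cZ= \cW_0\cong \cZ$.

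 Each map $\cI^m/\cI^{m+1}\ra \cJ^m/\cJ^{m+1}$ induced by $\xi$ is a surjection between isomorphic coherent sheaves on $\cZ$, so it is an isomorphism. By the local criterion for flatness, applied on smooth charts, $\xi$ is flat at every point of $\cW_0$. Since $\xi$ is an isomorphism over $\cZ$, it is \'etale at every point of $\cW_0$, and hence on a neighbourhood of $\cW_0$. A further application of Lemma~\ref{lem:shrink} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
 We may assume $S$ is affine and $\cX$ is quasi-compact. Let $s$ be the image of $x$ in $S$. The reduced closure of $x$ in $\cX_s$ has a dense open substack $\cZ$ that is a gerbe over an integral affine scheme $Y$ \cite[Tag 06RC]{Stacks}. The generic fibre of $\cZ\ra Y$ is the residual gerbe $\cG_x$; it is a gerbe over the function field $F$ of $Y$.

 We claim that $\cG_x$ is fundamental. Choose a finite extension $F'/F$ such that $\cG_x\otimes_F F'\cong BK$ for an affine group scheme $K$ over $F'$. Push a faithful representation of $K$ forward along the finite flat map $BK\ra \cG_x$. This gives a vector bundle on $\cG_x$, of rank $n$ say. Its pullback to $BK$ surjects onto the original representation, so is faithful. Over $\overline{F}$ its frame bundle is therefore $\GL_n/K_{\overline{F}}$, which is affine because $x$ has reductive stabiliser. This proves the claim.

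 The affine morphism $\cG_x\ra B\GL_n$ spreads out over a nonempty affine open subset of $Y$. So after shrinking $Y$ we may assume $\cZ$ is fundamental. Now apply Theorem~\ref{thm:tube}.
\end{proof}

\begin{rem}
 Theorem~\ref{thm:stack} allows mixed characteristic because the vanishing theorem is only applied to associated graded objects, which live over a field. We do not know whether Theorem~\ref{thm:tube} holds for every fundamental closed substack that is not contained in a fibre.
\end{rem}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

We return to the $G$-variety $V$.

\begin{prop}
\label{prop:variety}
 Let $Z$ be a locally closed $G$-stable subvariety of $V$ such that $[Z/G]$ is fundamental. There exist an affine $G$-variety $W$ with $[W/G]$ fundamental and an \'etale $G$-equivariant morphism $\psi\colon W\ra V$ such that $\psi^{-1}(Z)$ is closed and is mapped isomorphically onto $Z$.
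\end{prop}

\begin{proof}
 Apply Theorem~\ref{thm:tube} to $[Z/G]\subseteq \cX:= [V/G]$. We get an \'etale morphism $\cW= [\Spec A/\Gamma]\ra \cX$; let $\cW_0$ be the preimage of $[Z/G]$. Set $W= \cW\times_\cX V$, so that $[W/G]= \cW$ and $W\ra V$ is \'etale. It remains to shrink $\cW$ around $\cW_0$ so that $W$ becomes an affine scheme.

 We have $W= [P/\Gamma]$, where $P= \Spec A\times_\cX V$. As $P$ is a $G$-torsor over $\Spec A$, it is affine, and it is reduced because it is smooth over $V$. Since $W$ is \'etale over $V$, all stabilisers of $\Gamma$ on $P$ are finite. So every point of $P$ is properly stable and the action of $\Gamma$ is proper \cite[Cor.~2.5]{MFK}. The stabiliser group scheme is then finite over $P$, so the points with nontrivial stabiliser form a closed $(G\times\Gamma)$-stable subset. This subset misses the preimage of $\cW_0$, because $W\times_V Z\cong Z$ is a scheme. By Lemma~\ref{lem:shrink} we may assume it is empty. Now $\Gamma$ acts freely on $P$, so $P\ra \Spec k[P]^\Gamma$ is a principal bundle \cite[Prop.~0.9]{MFK}. Hence $W= \Spec k[P]^\Gamma$ is an affine variety.
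\end{proof}

\begin{rem}
 If $G$ is reductive, then Proposition~\ref{prop:variety} applies to every affine locally closed $G$-stable subvariety $Z$. For if we embed $G$ in $\GL_n$, then both of the maps $[Z/G]\ra BG\ra B\GL_n$ are affine.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Let $K$ be the scheme-theoretic stabiliser of $v$ and embed $K$ in some $\GL_n$. Then $\GL_n/K$ is affine, so $[(G\cdot v)/G]= BK= [(\GL_n/K)/\GL_n]$ is fundamental. Apply Proposition~\ref{prop:variety} with $Z= G\cdot v$, and write $[W/G]= [\Spec A/\Gamma]$. A closed $G$-orbit in $W$ corresponds to a closed $\Gamma$-orbit in $\Spec A$ with isomorphic stabiliser. The latter orbit is affine, so the stabiliser is reductive.
\end{proof}

The fibres of $\psi$ are finite, so
\begin{equation}
\label{eqn:conn}
 G_u^0= G_{\psi(u)}^0 \quad\mbox{for all $u\in W$}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
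 Let $v\in V_{\rm red}$ and apply Theorem~\ref{thm:main} to $V_0$. By (\ref{eqn:conn}), all orbits in $W$ have the same dimension. So they are all closed and all have reductive stabiliser. By (\ref{eqn:conn}) again, the open neighbourhood $\psi(W)$ of $v$ lies in $V_{\rm red}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HM}]
 Take $\psi\colon W\ra V$ as in Theorem~\ref{thm:main}, and let $w$ be the point over $v$. As $\psi$ is open, $w$ lies in the closure of $\psi^{-1}(G\cdot u)$, which is a finite union of orbits. So $w\in \overline{G\cdot u'}$ for some $u'\in \psi^{-1}(u)$. Apply Kempf's theorem to $u'$ and the closed set $G\cdot w$, map to $V$, and use (\ref{eqn:conn}).
\end{proof}

\section{Proof of Theorem~\ref{thm:semicty}}
\label{sec:semicty}

In this section $G$ is reductive. We combine Theorem~\ref{thm:main} with Martin's analysis of the connected-stabiliser variety. For a subgroup $H$ of $G$, set $\Sigma_N(H)= \pi_G(H^N)$. If $H\leq P_\lambda$ then $\Sigma_N(H)= \Sigma_N(c_\lambda(H))$. If $H$ is reductive then $H^N/H\ra G^N/G$ is finite \cite[Thm.~4.5]{Mar}, so $\Sigma_N(H)$ is closed.

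Suppose $G$ is connected, $Y$ is an irreducible affine $G$-variety and $N\geq 3$. Let $\widetilde{C}$ be the closure in $Y\times G^N$ of $\{(u,\mathbf{g})\mid u\in Y_0,\ \mathbf{g}\in (G_u^0)^N\}$. We use two facts.
\begin{itemize}
 \item[(i)] $\widetilde{C}$ is irreducible and contains $Y\times\{\mathbf{1}\}$ \cite[Lem.~7.1]{Mar}.
 \item[(ii)] There are a nonempty open subset $Y_{\rm min}$ of $Y_0$ and a connected reductive subgroup $H$ of $G$, both independent of $N$, such that for each $u\in Y_{\rm min}$ some $c_\lambda(G_u^0)$ is conjugate to $H$ \cite[Thm.~7.6]{Mar}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:semicty}]
 The result for $G^0$ implies the result for $G$, so we assume $G$ is connected. By Theorem~\ref{thm:main} and (\ref{eqn:conn}), we may assume $V$ is affine and $G\cdot v$ is closed. Set $K= G_v$. Let $\Omega$ be the $G$-stable set of points $u$ such that $\Sigma_N(G_u^0)\subseteq \Sigma_N(K^0)$ for all $N$; by projection, it suffices to check this for $N\geq 3$. If $\Omega$ is not a neighbourhood of $v$, then the closure of $V\backslash\Omega$ has an irreducible component $Y$ through $v$, and $Y\backslash\Omega$ is dense in $Y$. So it is enough to show that $Y_{\rm min}\subseteq \Omega$ for every irreducible closed $G$-stable subset $Y$ containing $v$.

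 Fix such a $Y$ and fix $N\geq 3$. By (ii), $\Sigma_N(G_u^0)= \Sigma_N(H)$ for $u\in Y_{\rm min}$. The set $\Sigma_N(H)$ is closed and irreducible; let $e$ be its dimension. By (i) and density, the natural map $\widetilde{C}/G\ra G^N/G$ has image in $\Sigma_N(H)$. Consider the dominant morphism of irreducible varieties $q\colon \widetilde{C}/G\ra Y/G$. The fibre over the image of any $u\in Y_{\rm min}$ maps onto $\Sigma_N(H)$, so it has dimension at least $e$. Hence every irreducible component of the fibre $F$ over the image of $v$ has dimension at least $e$.

 Let $(u,\mathbf{g})\in \widetilde{C}$ represent a point of $F$. Then $\mathbf{g}\in G_u^N$ and $v\in \overline{G\cdot u}$. By Kempf's theorem there exists $\lambda$ such that $\lim_{a\ra 0}\lambda(a)\cdot (u,\mathbf{g})$ exists and lies over $G\cdot v$. So every point of $F$ is represented by a point of $\{v\}\times X$, where $X= \{\mathbf{g}\in K^N\mid (v,\mathbf{g})\in \widetilde{C}\}$.

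 Set $X_0= X\cap (K^0)^N$ and $X_1= X\backslash X_0$. Both sets are closed and $K$-stable, and $G\cdot v$ is closed, so the sets $G\cdot(\{v\}\times X_j)$ are closed and disjoint. Their images $F_0$ and $F_1$ therefore partition $F$ into closed subsets. By (i), $F_0$ is nonempty, so $\dim F_0\geq e$. As $X_0/K$ maps onto $F_0$, we get $\dim(X_0/K)\geq e$.

 The composite $X_0/K\ra K^N/K\ra G^N/G$ is finite. Thus $\pi_G(X_0)$ is a closed subset of $\Sigma_N(H)$ of dimension at least $e$. It follows that $\Sigma_N(H)= \pi_G(X_0)\subseteq \Sigma_N(K^0)$, and so $Y_{\rm min}\subseteq \Omega$.
\end{proof}

\section{Examples}
\label{sec:ex}

The examples below are known. We recall them to show that our statements cannot be sharpened in the obvious ways.

\begin{exmp}
 One cannot take $\psi$ in Theorem~\ref{thm:main} to be an open immersion. Let $G= k^*$ act on the nodal cubic $V$ obtained from ${\mathbb P}^1$ by identifying $0$ and $\infty$, and let $v$ be the node. The only $G$-stable open neighbourhood of $v$ is $V$, which is not affine. One can take $W$ to be the curve $xy= 0$ in $k^2$, with weights $1$ and $-1$.
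\end{exmp}

\begin{exmp}
\label{exmp:noslice}
 Theorem~\ref{thm:main} does not provide a slice, and in general none exists. Using a family of subgroups found by Lond, Martin constructs an irreducible $G$-variety $V$ for $G= B_4$ in characteristic 2 in which all stabilisers are connected, reductive and of the same dimension, but no conjugacy class of stabilisers occurs on a nonempty open set \cite[Ex.~8.3]{Mar}. Suppose some $W$ as in Theorem~\ref{thm:main} admitted an equivariant map to $G\cdot v$. By (\ref{eqn:conn}), every stabiliser on the open set $\psi(W)$ would be conjugate to a subgroup of $G_v$, and hence to $G_v$. This is a contradiction. The example also shows that the conclusion of Theorem~\ref{thm:semicty} cannot be improved to conjugacy into $G_v$.
\end{exmp}

\begin{exmp}
 Identity components are needed in Theorem~\ref{thm:semicty}. Let ${\rm char}(k)\neq 2,3$ and let $G= \SL_2(k)$ act on binary cubic forms. The form $v= x^2y$ has trivial stabiliser. Every neighbourhood of $v$ contains a form with distinct roots, and such a form is fixed by a semisimple element $g$ of order 3. We have $\pi_G(g)\neq \pi_G(1)$.
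\end{exmp}

\end{document}
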